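\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Onsager's dissipative solutions from prescribed initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In two and three dimensions the Euler equations have $C^\beta$ solutions with strictly decreasing energy for every $\beta<\frac13$, as Onsager predicted. In the known constructions the initial datum is produced by the iteration. We treat the Cauchy problem instead.

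We show that every finite-energy datum on $\T^2$ or $\T^3$ has a branching time $t_*\in[0,\infty]$. Before $t_*$ the admissible solution is unique, conserves energy and is the strong inviscid limit. After $t_*$ there are infinitely many admissible solutions of class $C^\beta$ with strictly decreasing energy. We then prove that $t_*=0$ for data with power-law roughness. This includes every bounded $BV$ vortex sheet, almost every planar Gaussian field with H\"older exponent in $(0,1)$, and almost every three-dimensional Gaussian field with Kolmogorov's spectrum. For the Gaussian fields we find the exact exponent of the largest possible initial energy loss.
\end{abstract}

\noindent\emph{Keywords}: Onsager's conjecture; Cauchy problem; wild initial data; vortex sheets; convex integration.

\section{Introduction and main results}

We consider the incompressible Euler equations
\begin{equation}\label{E}
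\partial_tv+\div(v\otimes v)+\nabla p=0,\qquad \div v=0,\qquad v|_{t=0}=v_0
\end{equation}
on $\T^d=\mathbb R^d/\Z^d$, $d\in\{2,3\}$. The datum $v_0\in L^2$ is divergence-free, and $E_0:=\|v_0\|_{L^2}^2$. A distributional solution is \emph{admissible} if it is weakly continuous in time with values in $L^2$ and $\|v(t)\|_{L^2}^2\le E_0$ for all $t$.

Onsager \cite{Ons} identified $\frac13$ as the H\"older threshold for energy conservation. Conservation above it was proved by Constantin, E and Titi \cite{CET}. Below it, the convex integration program of De Lellis and Sz\'ekelyhidi \cite{DLS10,DLS13} led to nonconservative solutions (Isett \cite{Ise}) and to prescribed energy profiles (Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV}) in three dimensions. The corresponding planar theorems are due to Giri and Radu \cite{GR} and to Du, Li and Ye \cite{DLY}.

Less is known when the datum is given. Data with infinitely many admissible solutions, called \emph{wild}, are dense in $L^2$ \cite{SW}, and the density persists for H\"older solutions below the Onsager threshold \cite{DS,DRS,DLY}. These results do not decide whether a particular datum is wild. In fact Galeati \cite{Gal} proved that the planar problem is well-posed for Baire-generic $L^2$ data. Demmel and Wiedemann \cite{DW} recently showed that every datum has a global admissible solution.

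The explicit data known to be wild have special structure. They include the flat vortex sheet \cite{Sz}, sufficiently regular planar sheets \cite{MS} and a power-law vortex \cite{Men}. The closest result to ours is that of Cheskidov, Zeng and Zhang \cite{CZZ}. They treat rough data which every radial Fourier multiplier maps to a steady solution, such as shear flows, and obtain dissipative solutions in $C_tL^2$. Nonuniqueness with $L^p$ vorticity has been proved for specially designed planar data \cite{Choi,Coi,HQSZ}. This leaves a basic question:
\begin{center}
\bf Which initial data give rise to Onsager's dissipative solutions?
\end{center}
Our first theorem says that they appear exactly when uniqueness fails.

\begin{thm}\label{T1}
For every divergence-free $v_0\in L^2(\T^d)$ there is $t_*\in[0,\infty]$ with the following properties.
\begin{enumerate}
\item[(a)] For $T<t_*$ there is exactly one admissible solution on $[0,T]$. It conserves energy, and all Leray--Hopf solutions with datum $v_0$ converge to it in $C([0,T];L^2)$ as the viscosity vanishes.
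\item[(b)] If $t_*<\infty$, there is a nondecreasing function $g>0$ on $(t_*,\infty)$ such that the following holds. For every $\beta<\frac13$ and every smooth $e$ on $(t_*,\infty)$ with $E_0-g\le e\le E_0$, there are infinitely many global admissible solutions with
\[
v\in C^\beta_{\rm loc}\big(\T^d\times(t_*,\infty)\big),\qquad \|v(t)\|_{L^2}^2=e(t)\quad\text{for }t>t_*.
\]
In particular, $e$ can be taken strictly decreasing.
\end{enumerate}
\end{thm}

The second theorem shows that rough data branch at once. Let $P_{\le N}$ be the Fourier multiplier $\chi(|k|/N)$, where $\chi$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $P_N=P_{\le2N}-P_{\le N}$.

\begin{defn}\label{rough}
Let $h<1$, $\kappa\ge0$ and $2h+\kappa>0$. The datum $v_0$ is \emph{rough of type} $(h,\kappa)$ if, as $N\to\infty$,
\[
\|P_Nv_0\|_{L^\infty}\le N^{-h+o(1)},\quad
\|P_Nv_0\|_{L^1}\le N^{-h-\kappa+o(1)},\quad
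\|v_0-P_{\le N}v_0\|_{L^2}\ge N^{-h-\frac\kappa2-o(1)}.
\]
\end{defn}

This describes H\"older exponent $h$ on a set of codimension $\kappa$, as in the $\beta$-model of turbulence \cite{FSN}. Similar intermittency conditions appear in \cite{CZZ}. We assume no symmetry, steadiness or smallness.

\begin{thm}\label{T2}
Let $v_0$ be rough of type $(h,\kappa)$. If $d=3$, assume $8h+3\kappa<4$. Then $t_*=0$. For every $\beta<\frac13$ and every
\[
m>m_0:=\frac{4h+3\kappa}{2(1-h)},
\]
there are infinitely many admissible solutions in $C([0,\infty);L^2)\cap C^\beta_{\rm loc}(\T^d\times(0,\infty))$ whose energy is strictly decreasing and equals $E_0-t^m$ for small $t$. Conversely, every admissible solution satisfies
\begin{equation}\label{upper}
E_0-\|v(t)\|_{L^2}^2\le t^{\frac{2h+\kappa}{1-h}-o(1)}\qquad\text{as }t\to0 .
\end{equation}
\end{thm}

\begin{cor}\label{C}
Theorem \ref{T2} applies to the following divergence-free data.
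\begin{enumerate}
\item[(i)] Almost every Gaussian field $\sum_{k\ne0}|k|^{-h-d/2}g_ke^{2\pi ik\cdot x}$, with $0<h<1$ if $d=2$ and $0<h<\frac12$ if $d=3$. Here the $g_k$ are standard complex Gaussian vectors orthogonal to $k$, independent apart from $g_{-k}=\overline{g_k}$.
\item[(ii)] Every $v_0\in BV\cap L^\infty(\T^d)$ whose jump set has positive $\mathcal H^{d-1}$ measure.
\item[(iii)] For $d=2$, every field that is smooth away from one point and is, near that point, nonconstant and homogeneous of degree $h\in(-1,1)$.
\end{enumerate}
\end{cor}

In (i) we have $\kappa=0$, so the two exponents in Theorem \ref{T2} agree. For Kolmogorov's spectrum, $h=\frac13$, the largest possible energy loss is $t^{1+o(1)}$, in agreement with the predicted finite dissipation rate.

\begin{rem}
The exponent $\frac13$ cannot be raised, by \cite{CET}. Data in $C^{1+\gamma}$, $\gamma>0$, have $t_*>0$ by weak--strong uniqueness, and by \cite{Gal} a mere lack of regularity does not force $t_*=0$. The existence statement contained in Theorem \ref{T1} is that of \cite{DW}.

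We do not prove H\"older bounds that are uniform as $t\downarrow t_*$, so our solutions do not belong to the class used for the density theorems of \cite{DRS,DLY}. We do not address the local energy inequality or the inviscid limit after $t_*$. We do not know whether the restriction for $d=3$ is necessary.
\end{rem}

\section{Overview of the approach}

We write $f\equiv f'$ if two vector fields differ by a gradient, and we work with the Euler--Reynolds system
\begin{equation}\label{ER}
\partial_tv+\div(v\otimes v+R)\equiv0,\qquad\div v=0,\qquad R=R^T .
\end{equation}
When $R\ge0$, the quantity $\|v\|_{L^2}^2+\int\tr R$ is the energy that convex integration needs in order to turn $v$ into a solution. There are three ingredients.

\emph{Restarting.} Solutions of \eqref{ER} with $R\ge0$ and total energy at most $E_0$ form a convex set. This is the relaxed setting of \cite{DM,BDS}; convexity of such solution sets is also exploited in \cite{Las}. If one of them has $\|v(t)\|_{L^2}^2<E_0$, we restart it at time $t$ with the lower energy. Averaging countably many restarts leaves spare energy at every time after $t_*$.

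\emph{Growth of the spare energy.} Let $B=E-\|v\|_{L^2}^2$, with $E$ slightly larger than $E_0$. We spend all of $B$ on a stress placed where the flow is compressed most strongly. Then $B'=2\sigma B$, where $\sigma$ is the largest compression rate. If $B$ grows slowly, the flow is therefore almost Lipschitz and almost unforced. Kelvin's theorem then preserves the circulation carried by the rough datum, which forces $\sigma$ to be large. Hence $B$ grows at a rate that does not depend on its initial value.

\emph{Planar cellular flows.} We need a convex integration scheme with exact energy on an open time interval. We use the gluing of \cite{Ise} and the cutoffs of \cite{BDSV}, with parameters depending on time. The Mikado flows of \cite{DS} do not exist in the plane, which is why \cite{GR,DLY} use a Newton iteration. We replace them by a family of exact steady flows, one for each nearby flat metric and each nearly isotropic stress. They come from bifurcation with an adjustable nonlinearity, a device used near the Kolmogorov flow in \cite{CEW}. The first step of the scheme uses oscillation in time, as in \cite{CL,GR}.

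\medskip\noindent{\bf Organization of this paper.} Section \ref{S3} proves Theorem \ref{T1}, and Section \ref{S4} proves Theorem \ref{T2} and Corollary \ref{C}. The standard results we quote are listed in the appendix as (A1)--(A6).

\medskip\noindent{\bf Notation.} The norms $\|\cdot\|_n$ and $\|\cdot\|_{n+\alpha}$ are spatial H\"older norms at a fixed time. We set $(\div G)_k=\partial_jG_{jk}$, and $\mathbb P$ is the Leray projection. The operator
\[
\cR f=\Delta^{-1}\big(\nabla f+\nabla f^T-(\div f)\Id\big)
\]
takes symmetric values, satisfies $\div\cR f=f-\int f$, and is bounded on $C^0$ and from $H^{-1}$ to $L^2$. Constants in $\lesssim$ may depend on the number of derivatives.

\section{The construction of dissipative weak solutions}\label{S3}

\subsection{Iteration proposition}

Let $J=(t_*,\infty)$. Most of this section is devoted to the following result.

\begin{prop}\label{real}
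Let $(\bar v,\bar R)$ be a smooth solution of \eqref{ER} on $\T^d\times J$ with $\bar R$ positive definite. Let $e$ be smooth and bounded on $J$, with $e>\|\bar v\|_{L^2}^2+\int\tr\bar R$. For every $\beta<\frac13$ and every continuous $\epsilon_0:J\to(0,\infty)$, the Euler equations have a solution $v\in C^\beta_{\rm loc}(\T^d\times J)$ with
\[
\|v(t)\|_{L^2}^2=e(t),\qquad \|v(t)-\bar v(t)\|_{H^{-1}}\le\epsilon_0(t).
\]
\end{prop}

By the scaling $v\mapsto\lambda v(x,\lambda t)$ we may assume $e\le1$. Fix $\eta\in(0,\frac12)$ with
\begin{equation}\label{eta}
(1+\eta)\beta<\tfrac12(1-\eta)(1-\beta),\qquad\text{and put}\quad\alpha=\eta^2/20 .
\end{equation}
Let $A_*$ be a large constant depending on $\eta$. A \emph{state} consists of a smooth solution $(v,R)$ of \eqref{ER} on $\T^d\times J$ and smooth functions $A(t),\delta(t)$ such that, on $J$,
\begin{gather}
\|v\|_1\le A,\qquad\|R\|_0\le A^{-6\alpha}\delta,\qquad\delta\le e-\|v\|_{L^2}^2\le2\delta,\label{st1}\\
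A\ge\max\Big\{A_*,\frac1{t-t_*}\Big\},\quad \frac1A\le\delta\le1,\quad|e'|\le A\delta,\quad\frac{|A'|}A+\frac{|\delta'|}\delta\le A^{3/4}.\label{st2}
\end{gather}

\begin{prop}[Iteration]\label{iter}
For every state $(v,R,A,\delta)$ there is a state $(v_+,R_+,A_+,\delta_+)$ with $A_+=A^{1+\eta}$, $\delta_+=\delta A^{-\eta(1-\eta)}$ and
\[
\|v_+-v\|_0\lesssim\delta^{1/2},\qquad\|v_+-v\|_{H^{-1}}\lesssim A^{-\alpha}.
\]
\end{prop}

\begin{prop}[First step]\label{first}
For every continuous $\epsilon_1:J\to(0,\infty)$ there is a state with $A^{-\alpha}+\|v-\bar v\|_{H^{-1}}\le\epsilon_1$.
\end{prop}

\noindent\textbf{Propositions \ref{iter} and \ref{first} imply Proposition \ref{real}.}
Denote the successive states by $(v^q,R^q,A_q,\delta_q)$. Then $A_q=A_0^{(1+\eta)^q}$ and $\delta_q=\delta_0(A_0/A_q)^{1-\eta}$. By interpolation,
\[
\|v^{q+1}-v^q\|_\beta\lesssim\delta_q^{(1-\beta)/2}A_q^{(1+\eta)\beta},
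\]
and by \eqref{eta} these bounds are summable, locally uniformly in $t$. The limit $v$ solves the Euler equations and has energy $e$. Moreover $\|v-\bar v\|_{H^{-1}}\le\epsilon_1+C\sum A_q^{-\alpha}\lesssim\epsilon_1$.

Since $\mathbb P$ is bounded on $C^\beta$, the mollification of $v$ at scale $\ell$ has time derivative $O(\ell^{\beta-1})$. Taking $\ell=|t-t'|$ gives the $C^\beta$ regularity in time. \qed

\subsection{Cellular flows}

For an invertible matrix $F$ write $D=F^T\nabla_\xi$. Let $\la\cdot\ra$ denote the average over $\xi\in\T^d$.

\begin{lem}\label{cell}
There are smooth functions $W(F,H,\xi)$ and $P(F,H,\xi)$, defined for $\xi\in\T^d$, for $F$ near $\Id$ and for symmetric $H$ near $\Id$, such that
\[
D\cdot W=0,\quad D\cdot(W\otimes W)+DP=0,\quad\la W\ra=0,\quad\la P\ra=0,\quad\la W\otimes W\ra=H .
\]
\end{lem}

\begin{proof}
If $d=3$, take $P=0$ and $W=F^{-1}M(FHF^T,\xi)$, where $M$ is the Mikado flow of (A5). Let $d=2$.

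\emph{A base flow.} Choose $F_0$ with $|F_0^T(a,b)|^2=2a^2+ab+3b^2$. The equation $|F_0^Tk|^2=36$ reads $(4a+b)^2+23b^2=288$. Its only integer solutions are
\[
\pm k_1=\pm(3,2),\qquad\pm k_2=\pm(-4,2),\qquad\pm k_3=\pm(-3,3).
\]
The integer relations among $k_1,k_2,k_3$ are the multiples of $6k_1+15k_2-14k_3=0$.

The vectors $\zeta_j=F_0^Tk_j$ have equal length. They are therefore parallel to the sides of a triangle with side lengths $6,15,14$, which is acute and scalene. If $\vartheta_j$ is the angle opposite the $j$th side, then $\sum_j\sin(2\vartheta_j)\,\zeta_j^\perp\otimes\zeta_j^\perp$ is a multiple of $\Id$. The three weights are positive and distinct.

Put $\psi_a=\sum a_j\cos(2\pi k_j\cdot\xi)$. For $F=F_0$,
\begin{equation}\label{base}
\la D^\perp\psi_a\otimes D^\perp\psi_a\ra=2\pi^2\sum_ja_j^2\,\zeta_j^\perp\otimes\zeta_j^\perp .
\end{equation}
This equals $\Id$ at a point $a^0$ whose entries are positive and distinct. The right side has invertible derivative at $a^0$, because the matrices $\zeta_j^\perp\otimes\zeta_j^\perp$ form a basis of the symmetric matrices.

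\emph{Changing the metric.} For $(F,a)$ near $(F_0,a^0)$ we solve
\begin{equation}\label{semi}
D\cdot D\psi+144\pi^2\psi=c_1\psi+c_2\psi^3+c_3\psi^5,\qquad\psi=\psi_a+\phi .
\end{equation}
The unknowns are $c\in\mathbb R^3$ and an even function $\phi\in H^2(\T^2)$ orthogonal to $\mathcal N=\operatorname{span}\{\cos(2\pi k_j\cdot\xi)\}$. When $F=F_0$, the pair $(\phi,c)=0$ is a solution for every $a$, and $\mathcal N$ is the even kernel of the left side. The linearization in $(\phi,c)$ is thus an isomorphism onto the even $L^2$ functions, provided the projections of $\psi_a,\psi_a^3,\psi_a^5$ onto $\mathcal N$ are linearly independent.

These projections are multiples of the gradients in $a$ of $\la\psi_a^2\ra,\la\psi_a^4\ra,\la\psi_a^6\ra$. There is no relation $\sum n_jk_j=0$ with $0<\sum|n_j|\le6$. Hence these moments are the same as if the three phases were independent. The corresponding cumulants are
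\[
\tfrac12\textstyle\sum a_j^2,\qquad-\tfrac38\sum a_j^4,\qquad\tfrac54\sum a_j^6 .
\]
Their gradients are independent at $a^0$, by Vandermonde's determinant. Moments and cumulants are related by a triangular change of variables, so the same is true of the moments.

The implicit function theorem and elliptic regularity now give a smooth solution $\psi(F,a,\xi)$ of \eqref{semi}. It satisfies $D\cdot D\psi=f'(\psi)$ for a polynomial $f$. Consequently $W=D^\perp\psi$ is a steady flow with pressure $P=f(\psi)-\frac12|W|^2$, from which we subtract the mean. By \eqref{base} and the implicit function theorem, we can choose $a=a(F,H)$ so that $\la W\otimes W\ra=H$.

This proves the lemma for $F$ near $F_0$. Choose $F_1$ near $F_0$ of the form $Z/n$, with $Z$ an integer matrix and $n\in\mathbb N$. Then $W(F_1F,H,Z\xi)$ and $P(F_1F,H,Z\xi)$ have the required properties for $F$ near $\Id$.
\end{proof}

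\subsection{Adding one wave}

Let $v$ be smooth and divergence-free on a time interval, and write $D_t=\partial_t+v\cdot\nabla_x$. Let $D_t\Phi=0$, with $\Phi-x$ periodic, and put $F=\nabla\Phi$. Assume that $\mu\in\mathbb N$, $\ell\le1$ and $\tau>0$ satisfy, for a fixed $c>0$,
\begin{equation}\label{wh}
|F-\Id|\le\tfrac12,\qquad\|F\|_n+\tau\|\nabla v\|_n\lesssim\ell^{-n}\quad(n\ge0),\qquad\mu\ell\ge\mu^c .
\end{equation}
For a function $f(x,t,\xi)$ put $[f]=f(x,t,\mu\Phi(x,t))$. Then
\[
\nabla[f]=[\nabla_xf]+\mu[Df],\qquad D_t[f]=[D_tf].
\]
We write $f\in\cO(K)$ if $\la f\ra=0$ and $|\nabla_x^n\nabla_\xi^{n'}f|\lesssim K\ell^{-n}$ for all $n,n'$. The operators $D$ and $(D\cdot D)^{-1}$ preserve $\cO(K)$.

\begin{lem}\label{wave}
Suppose that $W\in\cO(K)$, $D_tW\in\cO(K/\tau)$, $P\in\cO(K^2)$, $D\cdot W=0$ and $D\cdot(W\otimes W)+DP=0$. Then there are a smooth divergence-free field $w$ and a smooth symmetric tensor $G$ with
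\[
\partial_tw+\div(v\otimes w+w\otimes v+w\otimes w)\equiv\div\big(\la W\otimes W\ra+G\big).
\]
The field $w$ is supported in the $(x,t)$-support of $W$, and $G$ in its time support. They satisfy
\begin{gather*}
\mu\|w\|_{H^{-1}}+\|w\|_0+\mu^{-1}\|w\|_1\lesssim K,\\
\|G\|_0+\Big|\|v+w\|_{L^2}^2-\|v\|_{L^2}^2-\int\la|W|^2\ra\Big|\lesssim\frac K{\mu\tau}+\frac{K^2}{\mu\ell}.
\end{gather*}
\end{lem}

\begin{proof}
Let $\cR_F$ be defined like $\cR$, with $D$ in place of $\nabla$. For a vector field $f\in\cO(K')$,
\[
[f]=\mu^{-1}\div[\cR_Ff]-[\mu^{-1}\div_x\cR_Ff],\qquad\mu^{-1}\div_x\cR_Ff\in\cO(K'/\mu\ell).
\]
Hence $|\int[f]|\lesssim K'/\mu\ell$. Repeat this identity $\lceil1/c\rceil$ times and apply $\cR$ to the last remainder. We find that $[f]-\int[f]$ is the divergence of a symmetric tensor of size $O(K'/\mu)$.

Put $\Omega_{jk}=(D\cdot D)^{-1}(D_jW_k-D_kW_j)$ and
\[
w=\mu^{-1}\div[\Omega]=[W]+\mu^{-1}[\div_x\Omega].
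\]
This field is divergence-free because $\Omega$ is antisymmetric. It obeys the stated bounds, and $\|w-[W]\|_0\lesssim K/\mu\ell$.

Since $D_tF=-F\nabla v$, we have $D_t\Omega\in\cO(K/\tau)$. Thus the mean-zero field $D_tw+w\cdot\nabla v$ equals $[f]$ with $f\in\cO(K/\tau)$. Next, the terms of order $\mu$ cancel in
\[
\div[W\otimes W-\la W\otimes W\ra]+\nabla[P],
\]
so this mean-zero field equals $[f]$ with $f\in\cO(K^2/\ell)$. Finally $\|w\otimes w-[W\otimes W]\|_0\lesssim K^2/\mu\ell$. These three facts give $G$.

For the energy, an integration by parts gives $|\int v\cdot w|\lesssim K/\mu\tau$, and we use $|W|^2-\la|W|^2\ra\in\cO(K^2)$.
\end{proof}

\subsection{Mollification and gluing}

Fix a state and put
\[
\tau=A^{-1-3\alpha},\qquad\ell=\tau\delta^{1/2},\qquad\text{so that}\quad\ell^2A^2=A^{-6\alpha}\delta,\quad\ell^{-\alpha}\le A^{2\alpha}.
\]
By \eqref{st2}, a primitive $s(t)$ of $1/\tau$ maps $J$ onto $\mathbb R$. Also, $A,\delta,\tau,\ell$ vary by bounded factors on any interval of $s$-length at most $4$. Define $t_i$ by $s(t_i)=i$ for $i\in\Z$, and write $|f|_n=\sum_{j\le n}\ell^j\|f\|_{j+\alpha}$. The next lemma adapts \cite[Sections 3--4]{BDSV}.

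\begin{lem}\label{glue}
There is a smooth solution $(\tilde v,\tilde R)$ of \eqref{ER} such that $\tilde R$ is trace-free, vanishes unless $s\in\Z+[\frac13,\frac23]$, and
\begin{gather*}
\|\tilde v\|_0+|\nabla\tilde v|_n\lesssim A^{-\alpha}\tau^{-1},\qquad
|\tilde R|_n+\tau|(\partial_t+\tilde v\cdot\nabla)\tilde R|_n\lesssim A^{-\alpha}\delta,\\
\|\tilde v-v\|_0\lesssim A^{-\alpha}\delta^{1/2},\qquad
\big|\|\tilde v\|_{L^2}^2-\|v\|_{L^2}^2\big|\lesssim A^{-\alpha}\delta .
\end{gather*}
\end{lem}

\begin{proof}
Let $u_i=v*\varphi_{\ell(t_i)}$, where $\varphi$ is a radial mollifier. For $|s-i|\le1$, (A4) shows that $u_i$ solves \eqref{ER} with a stress $R_i$ satisfying $|R_i|_n\lesssim A^{-4\alpha}\delta$. By (A1), the Euler solution $V_i$ with $V_i(t_i)=u_i(t_i)$ exists for $|s-i|\le1$. Both $u_i$ and $V_i$ obey the first bound claimed for $\tilde v$.

Suppose that $a,b$ are divergence-free and obey this bound, and that a mean-zero divergence-free field $y$ satisfies $\partial_ty+a\cdot\nabla y+y\cdot\nabla b\equiv\div G$. We claim that
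\begin{equation}\label{lin}
|(\partial_t+a\cdot\nabla)\cR y|_n\lesssim\tau^{-1}|\cR y|_n+|G|_n .
\end{equation}
Indeed, put $z_{jk}=\Delta^{-1}(\partial_jy_k-\partial_ky_j)$. Then $y=\div z$ and $|z|_n\lesssim|\cR y|_n$. Moreover
\[
y\cdot\nabla b=\partial_j(z_{jk}\partial_kb),\qquad a\cdot\nabla y_l=\partial_j(a\cdot\nabla z_{jl})-\partial_k(z_{jl}\,\partial_ja_k).
\]
Hence $\div(\partial_tz+a\cdot\nabla z)\equiv\div G'$, where $|G'|_n\lesssim\tau^{-1}|z|_n+|G|_n$. The operator $\mathcal T=\cR\mathbb P\div$ has order zero and $\mathcal Tz=\cR y$. Therefore
\[
(\partial_t+a\cdot\nabla)\cR y=\mathcal TG'+[a\cdot\nabla,\mathcal T]z,
\]
and \eqref{lin} follows from (A2).

Apply \eqref{lin} to $V_i-u_i$, with $a=u_i$, $b=V_i$ and $G=R_i$. By (A3) and Gronwall's inequality, $|\cR(V_i-u_i)|_n\lesssim A^{-4\alpha}\tau\delta$.

The difference of the two radial mollifiers is $\Delta\varphi'$, where $\varphi'$ is compactly supported and $\|\nabla^n\varphi'\|_{L^1}\lesssim\ell^{2-n}$. Hence $\cR(u_i-u_{i+1})=(\nabla v+\nabla v^T)*\varphi'$, and $|\cR(u_i-u_{i+1})|_n\lesssim\ell^{2-\alpha}A\le A^{-\alpha}\tau\delta$. For $y=V_i-V_{i+1}$ we conclude that, on $[t_i,t_{i+1}]$,
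\begin{equation}\label{yb}
|\cR y|_n\lesssim A^{-\alpha}\tau\delta,\qquad|y|_n\lesssim A^{-\alpha}\delta^{1/2}.
\end{equation}

Let $\omega$ be a fixed cutoff function of $s-i$ that passes from $1$ to $0$ within $[\frac13,\frac23]$. On $[t_i,t_{i+1}]$ put $\tilde v=\omega V_i+(1-\omega)V_{i+1}$, and let $\tilde R$ be the trace-free part of
\[
-(\partial_t\omega)\cR y+\omega(1-\omega)\,y\otimes y .
\]
Then \eqref{ER} holds. The field $y$ satisfies the hypothesis of \eqref{lin} with $a=\tilde v$, $b=V_i+V_{i+1}-\tilde v$ and $G=0$. This bounds the material derivative of $\cR y$, and therefore that of $y=\div\cR y$. Together with \eqref{yb}, we get the bounds on $\tilde R$. The bound on $\tilde v-v$ follows from those on $\cR(V_i-u_i)$ and from $\|u_i-v\|_0\lesssim\ell A$.

Finally,
\[
\|\tilde v\|_{L^2}^2=\omega\|V_i\|_{L^2}^2+(1-\omega)\|V_{i+1}\|_{L^2}^2-\omega(1-\omega)\|y\|_{L^2}^2 .
\]
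Here $\|V_i\|_{L^2}^2=\|v(t_i)\|_{L^2}^2+O(\ell^2A^2)$, while $\frac d{dt}\|v\|_{L^2}^2=2\int R:\nabla v=O(A^{1-6\alpha}\delta)$. This gives the energy bound.
\end{proof}

\subsection{Proof of Proposition \ref{iter}}

The functions $A_+,\delta_+$ satisfy \eqref{st2} if $A_*$ is large. Take $\zeta\in C_c^\infty((0,1);[0,1])$ with $\zeta=1$ on $[\frac1{10},\frac9{10}]$, and put
\[
\zeta_i(x,t)=\zeta\big(s(t)-i+\tfrac15\sin2\pi x_1\big).
\]
These functions have disjoint supports, and $\sum\zeta_i^2=1$ on the support of $\tilde R$. Also $\sum\int\zeta_i^2\,dx$ is bounded below, uniformly in $t$. Define
\[
\rho(t)=\frac{e-\|\tilde v\|_{L^2}^2-\frac32\delta_+}{d\sum_i\int\zeta_i^2\,dx},\qquad H=\Id+\frac{\tilde R}\rho .
\]
By Lemma \ref{glue} and \eqref{st1}--\eqref{st2}, $\rho$ is comparable to $\delta$, $|\rho'|\lesssim\delta/\tau$ and $|H-\Id|\lesssim A^{-\alpha}$.

Let $\Phi_i$ be transported by $\tilde v$, with $\Phi_i(x,t_i)=x$. By (A3), $\|\nabla\Phi_i-\Id\|_n\lesssim A^{-\alpha}\ell^{-n}$ on the time support of $\zeta_i$. Put $\mu_i=\lceil A^{1+\eta-\alpha}\delta^{-1/2}\rceil$, evaluated at $t_i$. Then $\mu_i\ell$ is comparable to $A^{\eta-4\alpha}$ and $\mu_i\lesssim A^2$, so \eqref{wh} holds.

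Apply Lemma \ref{wave}, with $K=\delta^{1/2}$, to
\[
\zeta_i\rho^{1/2}\,W(\nabla\Phi_i,H,\xi),\qquad\zeta_i^2\rho\,P(\nabla\Phi_i,H,\xi),
\]
where $W,P$ come from Lemma \ref{cell}. We obtain fields $w_i$ with disjoint supports and tensors $G_i$. At most two indices are active at any time. Since
\[
\sum\zeta_i^2\rho H=\rho\sum\zeta_i^2\,\Id+\tilde R,
\]
the pair $v_+=\tilde v+\sum w_i$, $R_+=-\sum G_i$ solves \eqref{ER}. As $\tr H=d$, Lemma \ref{wave} gives
\[
\|R_+\|_0+\Big|e-\|v_+\|_{L^2}^2-\tfrac32\delta_+\Big|\lesssim\delta A^{-\eta+4\alpha}=\delta_+A^{-16\alpha},\qquad\|v_+\|_1\lesssim A^{1+\eta-\alpha}.
\]
This proves \eqref{st1} for large $A_*$. The bounds on $v_+-v$ follow from Lemmas \ref{wave} and \ref{glue}. \qed

\subsection{Proof of Proposition \ref{first}}

Let $r:J\to(0,1)$ be smooth, with $|r'|\le\frac1{10}$ and $r\le t-t_*$. Such a function can be chosen below any given positive continuous function. In this proof constants may depend on $t$ in a locally bounded way, but not on $r$. Divide $J$ into intervals $I$ with $\int_Idt/r=1$.

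Fix $I$ and let $t_I$ be its left endpoint. By (A5), the time average of $\bar R$ over $I$ equals $\sum_ja_j(x)^2\,e_j\otimes e_j$. The unit vectors $e_j$ have rational directions. These vectors, and the bounds on $a_j$, can be chosen locally uniformly in $t$. Pick $k_j\in\Z^d\setminus\{0\}$ orthogonal to $e_j$.

For a small, locally uniform $\epsilon'>0$, divide $I$ into subintervals $I_j$ whose lengths are proportional to $\int a_j^2+\epsilon'$. Choose $\chi_j\in C_c^\infty(\operatorname{int}I_j)$ with
\[
\int\chi_j^2\,dt=|I|,\qquad\chi_j^2\le(1+\epsilon')\frac{|I|}{|I_j|},\qquad|\chi_j'|\lesssim\frac1r .
\]
Then $\chi_j^2\int a_j^2\le\int\tr\bar R+O(\epsilon'+r)$. If $\epsilon'$ and $r$ are small, it follows that
\begin{equation}\label{gap}
\|\bar v\|_{L^2}^2+\sum_j\chi_j^2\int a_j^2\le e-\tfrac12\Big(e-\|\bar v\|_{L^2}^2-\int\tr\bar R\Big).
\end{equation}

Let $\Phi$ be transported by $\bar v$, with $\Phi(x,t_I)=x$, so that $F=\Id+O(r)$. Apply Lemma \ref{wave} with $K=\ell=1$, $\tau=r(t_I)$, $\mu=\lceil\tau^{-2}\rceil$, $P=0$ and
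\[
W_j=\sqrt2\,\chi_ja_j\,F^{-1}e_j\cos(2\pi k_j\cdot\xi).
\]
This gives waves $w_j$ with disjoint time supports and errors $O(r)$. Moreover $\la W_j\otimes W_j\ra=\chi_j^2a_j^2\,e_j\otimes e_j+O(r)$. On $I$ put
\[
w^{(t)}=\mathbb P\div\int_{t_I}^t\Big(\bar R-\sum_j\chi_j^2a_j^2\,e_j\otimes e_j\Big)dt',\qquad v=\bar v+w^{(t)}+\sum_jw_j .
\]
The field $w^{(t)}$ is $O(r)$ in $C^1_x$ and vanishes at both ends of $I$. Near these ends $\partial_tw^{(t)}=\mathbb P\div\bar R$. So the definitions on adjacent intervals join smoothly.

In the equation for $v$, the term $\partial_tw^{(t)}$ cancels the difference between $\bar R$ and the mean stress of the waves, up to $O(r)$. Hence $v$ solves \eqref{ER} with
\[
\|R\|_0+\|v-\bar v\|_{H^{-1}}\lesssim r,\qquad\|v\|_1\lesssim r^{-2},\qquad\Big|\frac d{dt}\|v\|_{L^2}^2\Big|=2\Big|\int R:\nabla v\Big|\lesssim r^{-1}.
\]
By \eqref{gap} and Lemma \ref{wave}, $\delta:=\frac23(e-\|v\|_{L^2}^2)$ has a locally uniform positive lower bound. With $A=r^{-3}$, all of \eqref{st1}--\eqref{st2} and the bound by $\epsilon_1$ hold once $r$ is small enough. \qed

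\subsection{Proof of Theorem \ref{T1}}\label{relax}

A \emph{relaxed solution of energy $E$} is a pair $(v,Q)$ on $[0,\infty)$ of the following kind. The field $v$ is divergence-free and weakly continuous in $L^2$, $Q(t)$ is a measurable family of symmetric matrix-valued measures, and
\[
\partial_tv+\div Q\equiv0,\qquad Q\ge v\otimes v,\qquad\tr Q(t)(\T^d)\le E\quad\text{for a.e. }t .
\]
These conditions are convex and weakly closed, and they bound $\partial_tv$ in a negative Sobolev space. So a sequence of relaxed solutions with energies tending to $E$ has a subsequence converging to one of energy $E$. The convergence of $v$ is weak in $L^2$, locally uniformly in time.

The same compactness applies to Leray--Hopf solutions as the viscosity vanishes. In particular, every datum has a relaxed solution of energy $\|v(0)\|_{L^2}^2$. We may therefore \emph{restart} a solution at any time $t$, with energy $\|v(t)\|_{L^2}^2$ from then on.

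Let $\mathcal S$ be the set of relaxed solutions with datum $v_0$ and energy $E_0$, and define
\[
t_*=\inf\big\{t:\ \|v(t)\|_{L^2}^2<E_0\text{ for some }(v,Q)\in\mathcal S\big\}.
\]

\emph{Proof of (a).} For $t<t_*$ every element of $\mathcal S$ has $\|v(t)\|_{L^2}^2=E_0$. Thus $Q=v\otimes v$, and $v$ is a strongly continuous solution of \eqref{E} on $[0,t_*)$. Applying this to the midpoint of two elements shows that they coincide there.

An admissible solution on $[0,T]$ extends to an element of $\mathcal S$ by restarting, so it equals $v$. Leray--Hopf solutions $v^\nu$ converge weakly to $v$, uniformly on $[0,T]$. The convergence is strong because $\|v^\nu-v\|_{L^2}^2\le2E_0-2\int v^\nu\cdot v$.

\emph{Proof of (b).} Choose $t_n\to t_*$ and elements of $\mathcal S$ with $\|v_n(t_n)\|_{L^2}^2=E_0-b_n<E_0$. Restart the $n$th at time $t_n$, and average them with weights $c_n=6/(\pi n)^2$. The result $(v,Q)\in\mathcal S$ satisfies
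\begin{equation}\label{g}
\tr Q(t)(\T^d)\le E_0-2g(t),\qquad g(t):=\tfrac12\sum_{t_n<t}c_nb_n .
\end{equation}
The function $g$ is nondecreasing and positive on $J$.

Take a locally finite partition of unity $\{\phi_n\}$ on $J$ with compact supports. Let $(v^{(n)},Q^{(n)})$ be space-time mollifications of $(v,Q)$ that use only later times. They satisfy \eqref{g}, and $Q^{(n)}\ge v^{(n)}\otimes v^{(n)}$ by Jensen's inequality. Put
\[
\bar v=\sum\phi_nv^{(n)},\qquad Y=\cR\sum\phi_n'v^{(n)}=\cR\sum\phi_n'(v^{(n)}-v),
\]
and, for a smooth function $\epsilon(t)>0$,
\[
\bar R=\sum\phi_nQ^{(n)}-\bar v\otimes\bar v-Y+\big(|Y|^2+\epsilon^2\big)^{1/2}\Id .
\]
Then $(\bar v,\bar R)$ is a smooth solution of \eqref{ER} with $\bar R>0$.

Since $v\in C_tH^{-1}$, small mollification scales make $\|Y(t)\|_{L^2}+\|\bar v(t)-v(t)\|_{H^{-1}}$ smaller than any given positive continuous function on $J$. We may thus arrange that
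\[
\|\bar v\|_{L^2}^2+\int\tr\bar R<E_0-g,\qquad\|\bar v(t)-v(t)\|_{H^{-1}}\to0\quad\text{as }t\downarrow t_* .
\]

Apply Proposition \ref{real} with $\epsilon_0(t)\to0$ as $t\downarrow t_*$. The resulting solution is bounded in $L^2$ and tends weakly to $v(t_*)$. Joined to $v|_{[0,t_*]}$, it is a global admissible solution. It differs from $\bar v$, because its energy is larger. Shrinking $\epsilon_0$ repeatedly therefore gives infinitely many solutions with the same $e$. \qed

\section{Rough initial data are wild}\label{S4}

Let $v_0$ be as in Theorem \ref{T2}, and from now on put $s=h+\frac\kappa2>0$. Interpolation between $L^1$ and $L^\infty$ gives $\|P_Nv_0\|_{L^2}\le N^{-s+o(1)}$. Hence
\begin{equation}\label{tail}
\|v_0-P_{\le N}v_0\|_{L^2}=N^{-s+o(1)} .
\end{equation}
The main step is the following. Note that $m_0<2$ is equivalent to $8h+3\kappa<4$.

\begin{prop}\label{loss}
Let $m>m_0$, with $m<2$ if $d=3$. For every sufficiently small $T>0$ there is $(v,Q)\in\mathcal S$ with $\|v(T)\|_{L^2}^2\le E_0-T^m$.
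\end{prop}

\subsection{A dissipative Galerkin system}

Let $\Pi$ be the orthogonal projection onto divergence-free trigonometric polynomials of degree at most $n$. For $v$ in its range, put
\[
\sigma(v)=\max_{x,\ |a|=1}\big(-a\cdot\nabla v(x)\,a\big).
\]
The symmetric part of $\nabla v$ is trace-free, so it is bounded by $C\sigma$. The inequalities of Korn and Morrey give, for every $\eps\in(0,1)$ and uniformly in $n$,
\begin{equation}\label{korn}
\|\nabla v\|_{L^2}\lesssim\sigma,\qquad|v(x)-v(y)|\lesssim_\eps\sigma\,|x-y|^{1-\eps}.
\end{equation}

Let $\mathcal K(v)$ be the set of positive semidefinite matrix-valued measures $\mathsf m$ with $\tr\mathsf m(\T^d)=1$ and $\int\nabla v:\mathsf m=-\sigma(v)$. It is nonempty, convex and weak-$*$ compact, and it has closed graph as a function of $v$. Fix $\epsilon\in(0,1)$ and put $E=E_0+\epsilon$. By (A6) we can solve
\begin{equation}\label{gal}
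\partial_tv+\Pi\div(v\otimes v+B\mathsf m)=0,\qquad\mathsf m(t)\in\mathcal K(v(t)),\qquad B=E-\|v\|_{L^2}^2,
\end{equation}
with $v(0)=\Pi v_0$. Testing with $v$ gives
\begin{equation}\label{B}
B'=2\sigma B,\qquad B(0)\ge\epsilon .
\end{equation}
In particular the solution is global.

We also need the usual relative energy estimate \cite{BDS}. For a smooth Euler solution $V$ put
\[
\mathcal E=E-\|v\|_{L^2}^2+\|v-V\|_{L^2}^2=E-2\int v\cdot V+\|V\|_{L^2}^2 .
\]
For a relaxed solution of energy $E$,
\[
\frac d{dt}\int v\cdot V=\int\big((v-V)\otimes(v-V)+Q-v\otimes v\big):\nabla V,
\]
and therefore
\begin{equation}\label{rel}
|\mathcal E'|\le C\|\nabla V\|_0\,\mathcal E .
\end{equation}
For \eqref{gal} the same inequality holds with the additional term $CE\|\nabla(V-\Pi V)\|_0$. This term tends to zero as $n\to\infty$.

\subsection{Growth of the spare energy}

Put $\gamma=m(1-h)-2s-\frac\kappa2$, which is positive because $m>m_0$. We choose $\theta>0$ small in terms of $h,\kappa,m$, and then $\eps>0$ small in terms of $\theta$. For large real $N$ set
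\[
M=N^{1+\eps},\qquad L=N^\theta,\qquad t_0=M^{h-1-2\eps},\qquad t_1=Lt_0,\qquad\ell=t_1N^{-s-\gamma/2}.
\]
We write $X\lessapprox Y$ if $X\le N^{C\eps}Y$ for all large $N$. Here, and in powers $L^C$, the constant $C$ depends only on $h,\kappa,m$. We have
\begin{equation}\label{par}
t_0\lessapprox N^{h-1}\lessapprox t_0,\qquad t_1^m\lessapprox L^mN^{-2s-\frac\kappa2-\gamma},\qquad N^{-C}\le\ell\le M^{-1}.
\end{equation}

\begin{lem}\label{grow}
There is $N_0$, independent of $\epsilon$, with the following property. If $N\ge N_0$ and $n$ is large enough in terms of $N$, then
\[
B(t_1)\le t_1^m\quad\Longrightarrow\quad B(t_0)\le t_0^m .
\]
\end{lem}

\begin{proof}
Suppose that $B(t_1)\le t_1^m$ and $B(t_0)>t_0^m$. Put $\Sigma(t)=\int_{t_0}^t\sigma$. By \eqref{B},
\begin{equation}\label{contra}
B\le t_1^m\ \text{ on }[0,t_1],\qquad e^{\Sigma(t_1)}\le L^{m/2}.
\end{equation}

\noindent\textbf{Step 1: a circulation survives until $t_0$.}
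Put $V_0=P_{\le2M}v_0$ and $\Theta_0=(P_{\le M}-P_{\le N})v_0$. By \eqref{tail},
\[
\|\Theta_0\|_{L^2}=N^{-s+o(1)},\qquad\|v_0-V_0\|_{L^2}=N^{-s-s\eps+o(1)}.
\]
Also $\int V_0\cdot\Theta_0\ge\|\Theta_0\|_{L^2}^2$ and $\|\Theta_0\|_{L^\infty}\lessapprox N^{-h}$. Write $\Theta_0=\nabla^\perp\Psi_0$ if $d=2$, and $\Theta_0=\curl\Psi_0$ if $d=3$. Since $\Theta_0$ has frequencies at least $N$, we can take
\begin{equation}\label{psi}
\|\Psi_0\|_{L^1}\lessapprox N^{-1-h-\kappa}=N^{h-1-2s}.
\end{equation}

We have $\|V_0\|_{1+\eps}\le M^{1-h+\eps+o(1)}$, so $t_0\|V_0\|_{1+\eps}\to0$. By (A1), the Euler solution $V$ with datum $V_0$ exists on $[0,t_0]$, and
\begin{equation}\label{V}
\int_0^{t_0}\|\nabla V\|_0\le1,\qquad\int_0^{t_0}\|\nabla^2V\|_0\le M .
\end{equation}

Solve $\partial_t\Theta+V\cdot\nabla\Theta=\Theta\cdot\nabla V$ with datum $\Theta_0$. Then $\Theta$ is divergence-free, $\|\Theta\|_{L^2}\lesssim\|\Theta_0\|_{L^2}$, and $\int V\cdot\Theta$ is constant in time. This is Kelvin's theorem. For large $n$, \eqref{rel}, \eqref{par} and \eqref{contra} give
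\[
\|(v-V)(t_0)\|_{L^2}^2\lesssim t_1^m+\|v_0-V_0\|_{L^2}^2=o\big(\|\Theta_0\|_{L^2}^2\big).
\]
Consequently
\begin{equation}\label{sig}
\int v(t_0)\cdot\Theta(t_0)\ge\tfrac12\|\Theta_0\|_{L^2}^2=N^{-2s+o(1)} .
\end{equation}

\noindent\textbf{Step 2: little energy lies below scale $\ell$.}
Take an even Schwartz function $\varrho\ge0$ of integral one whose Fourier transform is nonnegative and compactly supported. Put $u=v*\varrho_\ell$. For large $n$, $u$ solves \eqref{ER} exactly, with stress $G_1+G_2$, where
\[
G_1=(v\otimes v)*\varrho_\ell-u\otimes u\ge0,\qquad G_2=B\,\mathsf m*\varrho_\ell\ge0 .
\]
Let $B_\ell=E-\|u\|_{L^2}^2=\int\tr(G_1+G_2)$. Then $\|v-u\|_{L^2}^2\le\|v\|_{L^2}^2-\|u\|_{L^2}^2\le B_\ell$. By \eqref{korn},
\begin{equation}\label{u}
B_\ell\le B+C\ell^2\sigma^2,\quad\|G_1\|_0\lessapprox\ell^2\sigma^2,\quad\|\nabla u\|_0\lessapprox\sigma,\quad\|\nabla^2u\|_0\lessapprox\sigma/\ell .
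\end{equation}

The symmetric part of $\nabla u$ is bounded by $C\sigma$, so $|B_\ell'|\le C\sigma B_\ell$. By \eqref{contra}, $\sigma\lessapprox1/t_1$ at some time in $[t_0,t_1]$. At that time $B_\ell\lessapprox t_1^m+N^{-2s-\gamma}$. Gronwall's inequality, forward and backward, yields
\begin{equation}\label{Bl}
B_\ell\lessapprox L^CN^{-2s-\gamma}\qquad\text{on }[t_0,t_1].
\end{equation}

\noindent\textbf{Step 3: the circulation survives until $t_1$.}
Continue $\Theta$ to $[t_0,t_1]$ by $\partial_t\Theta+u\cdot\nabla\Theta=\Theta\cdot\nabla u$. Then $\Theta=(\nabla X\,\Theta_0)\circ X^{-1}$, where $X$ is the volume-preserving flow of $V$ followed by that of $u$. Only the symmetric part of the velocity gradient contributes to the growth of $|\nabla X|$. So \eqref{contra}, \eqref{V} and \eqref{u} give
\[
|\nabla X|+|(\nabla X)^{-1}|\lesssim L^C,\qquad|\nabla^2X|\lessapprox L^C/\ell .
\]
Since $\Theta_0$ has frequencies at most $2M\le2/\ell$, it follows that
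\[
\|\nabla\Theta\|_{L^2}\lessapprox L^CN^{-s}/\ell,\qquad\|\nabla\Theta\|_0\lessapprox L^CN^{-h}/\ell .
\]

Kelvin's identity now reads $\frac d{dt}\int u\cdot\Theta=\int(G_1+G_2):\nabla\Theta$. We have $\|G_1\|_{L^2}^2\le\|G_1\|_{L^1}\|G_1\|_0\lessapprox B_\ell\,\ell^2\sigma^2$ and $\|G_2\|_{L^1}\le t_1^m$. Using \eqref{par}, \eqref{Bl} and $\Sigma(t_1)\lessapprox1$, we obtain
\begin{align*}
\int_{t_0}^{t_1}\Big|\int G_1:\nabla\Theta\Big|\,dt&\lessapprox L^CN^{-s}\sup B_\ell^{1/2}\lessapprox L^CN^{-2s-\gamma/2},\\
\int_{t_0}^{t_1}\Big|\int G_2:\nabla\Theta\Big|\,dt&\lessapprox L^C\,t_1^m\,\frac{t_1}\ell\,N^{-h}\lessapprox L^CN^{-2s-\gamma/2}.
\end{align*}
By \eqref{Bl}, replacing $v(t_0)$ by $u(t_0)$ in \eqref{sig} causes an error of the same size. Choose $\theta$ so that $L^C\le N^{\gamma/4}$, and then $\eps$ small. We conclude that
\begin{equation}\label{sig2}
N^{-2s}\lessapprox\int u\cdot\Theta\qquad\text{on }[t_0,t_1].
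\end{equation}

\noindent\textbf{Step 4: the strain is large.}
If $d=2$, then $\Theta=\nabla^\perp\Psi$ with $\Psi=\Psi_0\circ X^{-1}$. If $d=3$, then $\Theta=\curl\Psi$ with $\Psi=((\nabla X)^{-T}\Psi_0)\circ X^{-1}$. In that case $(\partial_t+u\cdot\nabla)\Psi=-(\nabla u)^T\Psi$ for $t>t_0$. Hence $|\Psi|$ grows along trajectories at a rate at most $\max_{|a|=1}(-a\cdot\nabla u\,a)\le\sigma$. In both dimensions, \eqref{psi} and \eqref{V} give
\[
\|\Psi(t)\|_{L^1}\lessapprox N^{h-1-2s}e^{(d-2)\Sigma(t)} .
\]
Integrate by parts in \eqref{sig2} and use $\|\nabla u\|_0\lessapprox\sigma$. This gives
\[
t_0^{-1}\lessapprox\sigma(t)\,e^{(d-2)\Sigma(t)}\qquad\text{on }[t_0,t_1].
\]
Integrating in time, we get $L\lessapprox\Sigma(t_1)$ if $d=2$, and $L\lessapprox e^{\Sigma(t_1)}$ if $d=3$. When $\eps$ is small compared with $\theta$, both contradict \eqref{contra}; for $d=3$ we use $m<2$ here.
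\end{proof}

\begin{proof}[Proof of Proposition \ref{loss}]
Every small time is of the form $t_1(N)$ with $N\ge N_0$. Starting from $T_0=T$, define $T_{j+1}=t_0(N_j)$, where $t_1(N_j)=T_j$. Then $T_j\to0$. Fix $\epsilon$ and choose $j$ with $T_j^m<\epsilon$.

For large $n$, Lemma \ref{grow} applies to each of the first $j$ steps. If $B(T)\le T^m$, we would get $B(0)\le B(T_j)\le T_j^m<\epsilon$, contrary to \eqref{B}. Hence $\|v(T)\|_{L^2}^2\le E_0+\epsilon-T^m$.

Put $Q=v\otimes v+B\mathsf m$, which has total trace $E$. Let $n\to\infty$ and then $\epsilon\to0$. The compactness described in Section \ref{relax} and weak lower semicontinuity give the required element of $\mathcal S$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Given $m>m_0$, choose $m'\in(m_0,m)$, with $m'<2$ if $d=3$. Proposition \ref{loss} shows that $t_*=0$. It also shows that in \eqref{g} we may take $t_n=2^{-n}T$ and $b_n\ge t_n^{m'}$. Then $g(t)\gtrsim t^{m'}/\log^2(1/t)$, which exceeds $t^m$ for small $t$.

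Since $g$ is nondecreasing, there is a smooth, strictly decreasing $e\ge E_0-g$ that equals $E_0-t^m$ near $0$. Theorem \ref{T1}(b) provides the solutions. They are strongly continuous at $t=0$, because they are weakly continuous and their energy is at most $E_0$.

For \eqref{upper}, apply \eqref{rel} to an admissible solution, with $E=E_0$ and with $V$ as in Step 1. By \eqref{V},
\[
E_0-\|v(t_0)\|_{L^2}^2\le\mathcal E(t_0)\lesssim\|v_0-V_0\|_{L^2}^2=M^{-2s+o(1)},\qquad t_0=M^{h-1-2\eps}.
\]
Since $\eps>0$ is arbitrary, \eqref{upper} follows. \qed

\subsection{Proof of Corollary \ref{C}}

(i) At each point, $P_Nv_0$ is Gaussian with variance $O(N^{-2h})$. Bernstein's inequality, a union bound over $O(N^d)$ grid points and the Borel--Cantelli lemma give, almost surely, $\|P_Nv_0\|_{L^\infty}\lesssim N^{-h}\sqrt{\log N}$. It suffices to check this for dyadic $N$. The same bound holds in $L^1$. The law of large numbers gives $\|v_0-P_{\le N}v_0\|_{L^2}\gtrsim N^{-h}$. So the type is $(h,0)$.

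(ii) We have $\|P_Nv_0\|_{L^\infty}\lesssim1$ and $\|P_Nv_0\|_{L^1}\lesssim N^{-1}$. There are a subset $J'$ of the jump set, of positive $\mathcal H^{d-1}$ measure, and constants $c,r_0>0$ such that
\[
\inf_{a\in\mathbb R^d}\int_{B(x,r)}|v_0-a|^2\ge c\,r^d\qquad\text{for }x\in J',\ r<r_0 .
\]
Since $\|\nabla P_{\le N}v_0\|_0\lesssim N$, each such ball of radius $c'/N$, with $c'$ small, contributes $\gtrsim N^{-d}$ to $\|v_0-P_{\le N}v_0\|_{L^2}^2$. The set $J'$ has positive Hausdorff content, so it contains the centers of $\gtrsim N^{d-1}$ disjoint balls of this radius. The type is therefore $(0,1)$, and $8h+3\kappa=3<4$.

(iii) Place the singular point at the origin. Up to an error $O(N^{-\infty})$, $P_Nv_0$ is the periodization of $N^{-h}\Xi(Nx)$, where $\Xi$ is a nonzero Schwartz field. Since $\|v_0-P_{\le N}v_0\|_{L^2}\ge\|P_{2N}v_0\|_{L^2}$, the type is $(h,2)$. \qed

\appendix
\section{Analytic tools}

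Let $0<\alpha<1$. Items (A1)--(A4) are stated in \cite[Proposition 3.1 and Appendices A--D]{BDSV} for $d=3$; their proofs do not depend on the dimension.

\begin{enumerate}
\item[(A1)] A smooth divergence-free datum $V_0$ has a smooth Euler solution for $|t|\le c_\alpha/\|V_0\|_{1+\alpha}$. On this interval $\|V\|_{n+\alpha}\lesssim\|V_0\|_{n+\alpha}$ for $n\ge1$.

\item[(A2)] A smooth Fourier multiplier $\mathcal T$ that is homogeneous of degree zero is bounded on $C^{n+\alpha}$. For divergence-free $a$,
\[
\|[a\cdot\nabla,\mathcal T]f\|_{n+\alpha}\lesssim\|a\|_{1+\alpha}\|f\|_{n+\alpha}+\|a\|_{n+1+\alpha}\|f\|_\alpha .
\]

\item[(A3)] Let $|f|_n=\sum_{j\le n}\ell^j\|f\|_{j+\alpha}$, and suppose $|\nabla a|_n\lesssim\lambda/\tau$ for all $n$, with $\lambda\le1$. For $|t-t'|\lesssim\tau$,
\[
|f(t)|_n\lesssim|f(t')|_n+\Big|\int_{t'}^t|(\partial_t+a\cdot\nabla)f|_n\Big| .
\]
If $\Phi$ is transported by $a$ and $\Phi(x,t')=x$, then $\|\nabla\Phi-\Id\|_n\lesssim\lambda\ell^{-n}$.

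\item[(A4)] For a standard mollifier $\varphi$, one has $\|f*\varphi_\ell\|_{n+\alpha}\lesssim\ell^{-n-\alpha}\|f\|_0$ and
\[
\|(ff')*\varphi_\ell-(f*\varphi_\ell)(f'*\varphi_\ell)\|_{n+\alpha}\lesssim\ell^{2-n-\alpha}\|f\|_1\|f'\|_1 .
\]

\item[(A5)] (\cite[Section 2]{DS}; the first part is Nash's lemma.) On any compact set of positive definite matrices, $H=\sum\gamma_j(H)^2e_j\otimes e_j$ with finitely many smooth functions $\gamma_j$ and unit vectors $e_j$ of rational direction. If $d=3$, there is also a smooth field $M(H,\xi)$ with $\div_\xi M=0$, $\div_\xi(M\otimes M)=0$, $\la M\ra=0$ and $\la M\otimes M\ra=H$.

\item[(A6)] (\cite[Chapters 1--2]{AC}.) In finite dimension, a differential inclusion whose right side is upper semicontinuous, with nonempty compact convex values, has absolutely continuous solutions. They can be continued as long as they stay bounded. By Filippov's selection lemma, $\mathsf m(t)$ in \eqref{gal} can be chosen measurable.
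\end{enumerate}

\end{document}
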